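\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\RBS}{\mathrm{RBS}}
\newcommand{\KM}{K^{\mathrm{M}}}
\newcommand{\hypersum}{\mathop{\text{\Large$\boxplus$}}}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[Grassmannians over hyperfields and $K$-theory]{Grassmannians over Hyperfields and Algebraic $K$-theory}
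\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The matroids over a hyperfield $F$ form a poset under weak maps; for the hyperfield of signs this is the MacPhersonian. We prove that when $F$ is a field, the stable form of this poset is homotopy equivalent to Quillen's space $B\GL(F)^+$. Its homotopy groups therefore extend higher algebraic $K$-theory to hyperfields. For an arbitrary hyperfield we prove a stability theorem and show that the first obstruction to stability in rank $r$ is the Milnor $K$-group $\KM_r(F)$. This gives a common generalization of Matsumoto's theorem on $K_2$, Suslin's theorem on the homology of $\GL_r$, and the Stiefel--Whitney classes of Anderson and Davis.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Grassmannians classify vector bundles, and much of their importance comes from their homotopy type. MacPherson \cite{MacPherson} proposed a combinatorial substitute for the real Grassmannian: the poset of oriented matroids ordered by weak maps, now called the {\bf MacPhersonian}. In the theory of Baker and Bowler \cite{BB}, oriented matroids, linear subspaces, matroids, and valuated matroids are all instances of matroids over a hyperfield $F$, and the weak order makes sense for every $F$. In this paper we show that the homotopy theory of the resulting posets is a form of {\bf algebraic $K$-theory}.

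\subsection{Quillen $K$-theory}

Let $G_F(r,m)$ be the set of $F$-matroids of rank $r$ on $m$ elements. We write $N \leq M$ if the Pl\"ucker vector of $N$ is obtained from that of $M$ by setting some coordinates equal to zero. Letting $m$ tend to infinity gives a poset $G_F(r)$, and letting $r$ tend to infinity as well gives a poset $G_F$. No topology on $F$ is involved.

Our first main result is that for every field $k$,
\[
G_k \simeq B\GL(k)^+ .
\]
For infinite fields this holds rank by rank. It is therefore reasonable to define the {\bf higher $K$-groups of a hyperfield} by $K_n(F) := \pi_n(G_F)$. There is no general linear group over a hyperfield to which Quillen's construction could be applied; matroids take its place.

Over the field with two elements, the result is a statement about ordinary matroids. It implies that the finite poset of binary matroids of rank $r$ on $m$ elements, ordered by inclusion of their sets of bases, has
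\[
\pi_{2i-1} \cong \ZZ/(2^i-1), \qquad \pi_{2i}=0
\]
in all positive degrees below $\min(r,m-r)$.

\subsection{Stability and Milnor $K$-theory}

Our other results hold for {\em every} hyperfield. We prove that $G_F(r,m) \to G_F$ is $\min(r,m-r)$-connected, and we compute the first obstruction to stability in the rank:
\[
H_r\big(G_F(r),G_F(r-1)\big) \cong \KM_r(F).
\]
The right-hand side is the Milnor $K$-group, defined by generators and Steinberg relations. It follows that $K_2(F) \cong \KM_2(F)$, and that there are universal characteristic classes $c_r \in H^r(G_F;\KM_r(F))$.

\subsection{Relation to the work of Anderson and Davis}

For the hyperfield of signs $\mathbb{S}$, Anderson \cite{Anderson} computed the fundamental group and proved that $\pi_n(G_{\mathbb S}(r,m))$ is independent of $m$ for $m \geq r(n+2)$. Our bound is $m \geq r+n+1$. Anderson and Davis \cite{AD02} computed $\pi_2$ and constructed Stiefel--Whitney classes. Their construction rests on the topological representation theorem for oriented matroids, which is not available over a general hyperfield. In \cite{AD19} they began the topological study of Grassmannians over other hyperfields. Our posets correspond to the $0$-coarse topology of that paper, with $F^\times$ discrete.

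In our notation, the stable form of the MacPhersonian conjecture asserts that $G_{\mathbb S}(r) \simeq B\mathrm{O}(r)$; see \cite{Dobbins} for rank three. We do not settle that conjecture. We solve the corresponding problem for fields, and for $\mathbb{S}$ we obtain only the results which hold over all hyperfields.

\subsection{Relation to the work of Suslin and of Clausen and {\O}rsnes Jansen}

For an infinite field $k$, Suslin \cite{SuslinGL} proved that $H_r(\GL_r(k),\GL_{r-1}(k)) \cong \KM_r(k)$; see also \cite{NS}. His method uses configurations of vectors in general position, and depends on being able to add a generic vector to several configurations at once. This is not possible over a general hyperfield. We work instead with all matroids and the faces of their base polytopes. Configuration complexes and their connection with hypersimplices go back to Gelfand and MacPherson \cite{GM}, and complexes in which the rank also varies were compared with the homology of $\GL$ by Yagunov \cite{Yagunov}.

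For fields, what we prove directly is that $G_k(r)$ is homotopy equivalent to the reductive Borel--Serre category of Clausen and {\O}rsnes Jansen \cite{COJ}. The comparison of that category with the plus construction is theirs.

\subsection{Other related work}

Giansiracusa \cite{Giansiracusa} showed, in analogy with $K$-theory, that direct sum makes $\coprod_r G_{\mathbb S}(r)$ an $E_\infty$-space. The device of moving an element to a parallel copy, which we use in \S\ref{sec:stabilityproof}, appears there as well. Eppolito, Jun, and Szczesny \cite{EJS} defined $K$-groups of the category of pointed matroids, studied further by Wittich \cite{Wittich}; their construction is a different one, based on strong maps. Milnor $K$-theory of hyperfields has been studied algebraically by Roberto and Mariano \cite{RM}.

\subsection{Structure of the paper}

Section~\ref{sec:background} collects definitions and standard facts. The main theorems are stated, with examples, in Section~\ref{sec:results}. All proofs are in Section~\ref{sec:proofs}.

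\section{Hyperfields, matroids, and posets} \label{sec:background}

\subsection{Basic definitions}

A {\bf hyperfield} $F$ satisfies the axioms of a field, except that a sum $x \boxplus y$ is a non-empty subset of $F$, and $-x$ is the unique element with $0 \in x \boxplus -x$; see \cite[\S 2]{BB}. Besides fields, the basic examples are the Krasner hyperfield $\mathbb{K}$, the hyperfield of signs $\mathbb{S}$, and the tropical hyperfield $\mathbb{T}$.

\begin{defn}
A {\bf Grassmann--Pl\"ucker function} of rank $r$ on a finite set $E$ is a non-zero alternating function $\varphi : E^r \to F$ such that
\[
0 \in \hypersum_{i=1}^{r+1} (-1)^i \varphi(x_1,\ldots,\hat{x}_i,\ldots,x_{r+1})\, \varphi(x_i,y_1,\ldots,y_{r-1})
\]
for all $x_i,y_j \in E$. An {\bf $F$-matroid} is such a function up to multiplication by $F^\times$.
\end{defn}

The $r$-sets on which $\varphi$ is non-zero are the bases of an ordinary matroid, and words such as loop, parallel, and connected refer to this matroid. A {\bf cobasis} is the complement of a basis, and a {\bf coindependent set} is a subset of a cobasis. Over a field, an $F$-matroid is a spanning family $(v_e)_{e \in E}$ in an $r$-dimensional vector space, up to isomorphism.

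\subsection{Operations} \label{sec:operations}

We use the following operations on $F$-matroids.

\begin{itemize}
\item (Duals, minors, direct sums) See \cite[\S 3]{BB} and \cite{EJSHopf}. The Grassmann--Pl\"ucker function of the dual is, up to signs, the value of $\varphi$ on complementary sets.

\item (Rescaling) For $e \in E$ and $\lambda \in F^\times$, we may multiply by $\lambda$ every value of $\varphi$ which involves $e$.

\item (Pull-back) For any map $\rho : E' \to E$, the function $\varphi \circ \rho^r$ is a Grassmann--Pl\"ucker function if it is non-zero. In particular we may add parallel elements. We may also add loops, by extending $\varphi$ by zero.

\item (Faces) For $w : E \to \RR$, let $M_w$ be obtained from $M$ by keeping only the bases of minimum $w$-weight. All terms of a Grassmann--Pl\"ucker relation have the same total weight, so $M_w$ is an $F$-matroid. If $A_1,\ldots,A_t$ are the level sets of $w$ in increasing order, then
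\begin{equation} \label{eq:face}
M_w = \bigoplus_{j=1}^t \big(M | (A_1 \cup \cdots \cup A_j)\big) / (A_1 \cup \cdots \cup A_{j-1}).
\end{equation}
\end{itemize}

We call the $M_w$ the {\bf faces} of $M$. They correspond to the faces of the {\bf base polytope} $P_M$, the convex hull of the indicator vectors of the bases. The dimension of $P_M$ is $|E|$ minus the number of connected components of $M$ \cite{FS}. If $A$ is coindependent, we write $M \ominus A$ for the face obtained by turning the elements of $A$ into loops.

\begin{defn}
If $e$ and $f$ are distinct parallel elements of $M$, their {\bf gain} is
\[
g_M(e,f) := -\,\varphi(e,x_2,\ldots,x_r)/\varphi(f,x_2,\ldots,x_r),
\]
where $\{f,x_2,\ldots,x_r\}$ is a basis. By \cite[\S 6.3]{BB}, it does not depend on the basis.
\end{defn}

\subsection{Milnor $K$-theory}

\begin{defn}
The {\bf Milnor ring} $\KM_*(F)$ is the tensor algebra of the abelian group $F^\times$, modulo the relations
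\[
\{x,-x\}=0, \qquad \{x,y\}=0 \ \text{ whenever } 1 \in x \boxplus y .
\]
Here $\{x_1,\ldots,x_n\}$ denotes the class of $x_1 \otimes \cdots \otimes x_n$.
\end{defn}

Expanding $\{xy,-xy\}$ shows that $\{x,y\}=-\{y,x\}$.

\begin{example}
For a field this is Milnor's ring. For $n \geq 1$ we have $\KM_n(\mathbb{K})=0$, $\KM_n(\mathbb{S}) = \ZZ/2$, and $\KM_n(\mathbb{T}) \cong \bigwedge^n_{\ZZ} \RR$. For the quotient hyperfield $k/(k^\times)^2$ of a field $k$, we obtain $\KM_n(k)/2$.
\end{example}

\subsection{Posets}

Topological terms applied to a poset or a category refer to its nerve, and homology has integer coefficients unless stated otherwise. A map is {\bf $n$-connected} if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.

Poset maps $f,g$ with $f \leq g$ are homotopic. Quillen's Theorem A \cite{Quillen73} says that a functor $\Phi$ is a homotopy equivalence if all the comma categories $\Phi/y$ are contractible. In particular, a poset map $f : P \to Q$ is a homotopy equivalence if all the posets $f^{-1}(Q_{\leq y})$ are contractible, or if all the posets $f^{-1}(Q_{\geq y})$ are.

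\section{The $K$-theory of a hyperfield} \label{sec:results}

\subsection{The weak order}

\begin{defn}
Let $M$ and $N$ be $F$-matroids of rank $r$ on $E$. We write $N \leq M$ if they have Grassmann--Pl\"ucker functions with $\varphi_N(x) \in \{0,\varphi_M(x)\}$ for all $x \in E^r$. The resulting poset is the {\bf $F$-Grassmannian} $G_F(r,E)$, or $G_F(r,m)$ when $E=\{1,\ldots,m\}$.
\end{defn}

Adding a loop as a new last element, or a coloop as a new first element, defines commuting embeddings
\[
G_F(r,m) \to G_F(r,m+1), \qquad G_F(r,m) \to G_F(r+1,m+1).
\]
Duality preserves the weak order and exchanges these two kinds of embedding.

\begin{defn}
We put $G_F(r) := \bigcup_m G_F(r,m)$ and $G_F := \bigcup_r G_F(r)$. For $n \geq 1$, the {\bf $n$th $K$-group} of $F$ is $K_n(F) := \pi_n(G_F)$.
\end{defn}

The push-forward operation of \cite[\S 4]{BB} makes all of these functorial in $F$.

\subsection{Fields}

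For a flag $\cF$ in a finite-dimensional vector space $V$, let $U_{\cF}$ be the group of automorphisms which preserve $\cF$ and act trivially on its successive quotients. The {\bf reductive Borel--Serre category} $\RBS(V)$ of \cite{COJ} has the flags in $V$ as objects. A morphism $\cF' \to \cF$ is a coset $gU_{\cF'}$ in $\GL(V)$ such that $g\cF'$ refines $\cF$, and composition is multiplication. The trivial flag has automorphism group $\GL(V)$.

\begin{theorem} \label{thm:fields}
Let $k$ be a field and let $r \geq 1$.
\begin{enumerate}
\item $G_k(r)$ is homotopy equivalent to $\RBS(k^r)$.
\item If $k$ is infinite, then $G_k(r) \simeq B\GL_r(k)^+$, where the plus construction is taken with respect to $\SL_r(k)$.
\item For every $k$ we have $G_k \simeq B\GL(k)^+$. Thus $K_n(k)$ is Quillen's $K$-group for all $n \geq 1$.
\end{enumerate}
\end{theorem}

\begin{example}
Suslin \cite{SuslinLocal} proved that the maps $B\GL(\RR)^+ \to B\mathrm{O}$ and $B\GL(\CC)^+ \to B\mathrm{U}$ are isomorphisms on homology with finite coefficients. With such coefficients, the posets $G_{\RR}$ and $G_{\CC}$ are therefore models for $B\mathrm{O}$ and $B\mathrm{U}$, although their definition ignores the topology of $\RR$ and $\CC$.
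\end{example}

\subsection{Stability}

\begin{theorem} \label{thm:stability}
Let $F$ be a hyperfield. The embedding $G_F(r,m) \to G_F(r,m+1)$ is $(m-r)$-connected, and the embedding $G_F(r,m) \to G_F(r+1,m+1)$ is $r$-connected. Consequently
\[
\pi_n\big(G_F(r,m)\big) \cong K_n(F) \qquad \text{for } 1 \leq n < \min(r,m-r).
\]
\end{theorem}

\begin{example}
Quillen \cite{Quillen72} proved that $K_{2i-1}(\FF_q) \cong \ZZ/(q^i-1)$ and $K_{2i}(\FF_q)=0$ for $i \geq 1$. An $\FF_2$-matroid is the same thing as a binary matroid, so the statement in the introduction follows. For instance, the poset of binary matroids of rank $4$ on $8$ elements has $\pi_3 \cong \ZZ/3$.
\end{example}

\subsection{The first obstruction to stability}

By Theorem~\ref{thm:stability}, the pair $(G_F(r),G_F(r-1))$ has no homology below degree $r$.

\begin{theorem} \label{thm:milnor}
For every hyperfield $F$ and every $r \geq 1$ there is an isomorphism, natural in $F$,
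\[
H_r\big(G_F(r),G_F(r-1)\big) \cong \KM_r(F).
\]
The map from $H_r(G_F(r))$ to this group is surjective, and the map $H_r(G_F(r)) \to H_r(G_F)$ is an isomorphism.
\end{theorem}

In particular, the range of stability in the rank cannot be improved when $\KM_r(F) \neq 0$.

\begin{corollary} \label{cor:matsumoto}
For every hyperfield $F$ we have $K_1(F) \cong F^\times$ and $K_2(F) \cong \KM_2(F)$.
\end{corollary}

\begin{corollary} \label{cor:classes}
There are classes $c_r \in H^r(G_F;\KM_r(F))$, natural in $F$, with the following property. For every abelian group $A$, the map $h \mapsto h_*(c_r)$ is a bijection from $\mathrm{Hom}(\KM_r(F),A)$ to the set of classes in $H^r(G_F;A)$ which vanish on $G_F(r-1)$.
\end{corollary}

\begin{example}
For a field, Corollary~\ref{cor:matsumoto} becomes Matsumoto's theorem \cite{Matsumoto}, and for an infinite field Theorem~\ref{thm:milnor} becomes Suslin's theorem \cite{SuslinGL}. For $\mathbb{S}$, we recover $\pi_2(G_{\mathbb S}) \cong \ZZ/2$. We also find that there is exactly one non-zero mod $2$ class of degree $r$ which vanishes in rank $r-1$, so $c_r$ is the Stiefel--Whitney class $w_r$ of \cite{AD02}.
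\end{example}

\begin{remark}
Our $F$-matroids are the strong $F$-matroids of \cite{BB}. The proofs use only the three-term relations and the operations of \S\ref{sec:operations}, so the results of this section hold equally for weak $F$-matroids.
\end{remark}

\section{Proofs} \label{sec:proofs}

We treat arbitrary hyperfields in \S\S\ref{sec:loopless}--\ref{sec:milnorproof} and fields in \S\S\ref{sec:weakmaps}--\ref{sec:flags}. It is convenient to prove Theorem~\ref{thm:milnor} in its dual form, where the degree is the corank. Thus in \S\S\ref{sec:loopless}--\ref{sec:symbol} we let $E$ be a set with $r+c$ elements and put
\[
X := G_F(r,E), \qquad X_e := \{ M \in X \mid e \text{ is a loop of } M\}, \qquad Y := \bigcup_{e \in E} X_e .
\]
The subposets $X_e$ and $Y$ are closed downwards.

\subsection{The homology carried by loopless matroids} \label{sec:loopless}

On the exterior algebra of $\ZZ^E$, let $\iota_e$ be the antiderivation sending $e$ to $1$ and all other elements of $E$ to $0$, and let $\partial = \sum_e \iota_e$. For $M \in X$, define
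\[
L(M) := \Big\{ z \in \bigwedge\nolimits^c \ZZ^E \;\Big|\; \partial z = 0, \text{ and each monomial of } z \text{ is a cobasis of } M \Big\}.
\]
If $N \leq M$ then $L(N) \subseteq L(M)$. We form the colimit of abelian groups
\[
T_c(E) := \colim_{M \in X} L(M).
\]

\begin{lemma} \label{lem:colimit}
\begin{enumerate}
\item The pair $(X,Y)$ is $(c-1)$-connected, and $H_c(X,Y) \cong T_c(E)$.
\item Let $P'_M$ be the union of the faces of $P_M$ whose matroids have a loop. Then $H_c(P_M,P'_M) \cong L(M)$, compatibly with inclusions of faces.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I(M)$ be the poset of non-empty coindependent sets of $M$. It is the face poset of a matroid complex of dimension $c-1$, so it is homotopy equivalent to a wedge of $(c-1)$-spheres \cite{Bjorner}. Its top reduced homology group is $L(M)$.

Sending $N$ to its set of loops and $A$ to $M \ominus A$ defines order-reversing maps between $Y \cap X_{\leq M}$ and $I(M)$. Both composites are comparable with the identity, so these maps are homotopy equivalences. The first is natural in $M$. Since $X_{\leq M}$ is contractible, the pair $(X_{\leq M}, Y \cap X_{\leq M})$ is $(c-1)$-connected, and its homology is $L(M)$, concentrated in degree $c$. As $M \ominus A$ is a face, the same argument applies to the poset of faces of $M$. This proves (2).

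The pair $(X,Y)$ is the homotopy colimit of the pairs $(X_{\leq M}, Y \cap X_{\leq M})$, because the $M$ lying above a given chain form a poset with a least element. Homotopy colimits preserve connectivity. The homology spectral sequence of this homotopy colimit has a single non-zero row, whose first entry is $T_c(E)$. This proves (1).
\end{proof}

\subsection{Stability} \label{sec:stabilityproof}

Suppose that $c \geq 1$, and fix $o \in E$.

\begin{lemma} \label{lem:compress}
The inclusion $(Y,X_o) \to (X,X_o)$ is homotopic, as a map of pairs, to a map with image in $X_o$.
\end{lemma}

\begin{proof}
Let $\widetilde{Y}$ be the set of pairs $(M,J)$ in which $J$ is a non-empty set of loops of $M$, ordered componentwise. Let $p : \widetilde{Y} \to Y$ be the projection. The map $(N,J) \mapsto (M,J)$ deformation retracts $p^{-1}(Y_{\geq M})$ onto $p^{-1}(M)$, which has a greatest element. The same holds over $X_o$. Hence $p : (\widetilde{Y},p^{-1}(X_o)) \to (Y,X_o)$ is a homotopy equivalence of pairs.

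Let $a(M,J)$ be the pull-back of $M$ along the map $E \to E$ which sends $J$ to $o$ and fixes all other elements. In other words, we replace the loops in $J$ by copies of $o$. Then $o$ is not a coloop of $a(M,J)$, so we may put $b(M,J) := a(M,J) \ominus \{o\}$. The maps $a$ and $b$ are order-preserving, and $p \leq a \geq b$. All three maps agree on $p^{-1}(X_o)$, and $b$ takes values in $X_o$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Take $E = \{1,\ldots,m+1\}$ and $o=m+1$, so that $c-1=m-r$. Consider a map $(D^i,S^{i-1}) \to (X,X_o)$ with $i \leq c-1$. It can be deformed into $Y$ by Lemma~\ref{lem:colimit}, and then into $X_o$ by Lemma~\ref{lem:compress}. This proves the first assertion. The second follows by duality, and the third by passing to the union.
\end{proof}

The operator $\iota_e$ maps $L(M)$ to $L(M \backslash e)$ if $e$ is not a coloop, and is zero on $L(M)$ otherwise. It therefore induces a map $\iota_e : T_c(E) \to T_{c-1}(E \setminus e)$.

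\begin{lemma} \label{lem:inject}
The map $H_c(X,X_o) \to H_c(X,Y) = T_c(E)$ is injective, and its image is annihilated by $\iota_e$ for every $e \neq o$.
\end{lemma}

\begin{proof}
Injectivity follows from Lemma~\ref{lem:compress} and the exact sequence of the triple $(X,Y,X_o)$. Let $Y' = \bigcup_{f \neq e} X_f$. Since $X_o \subseteq Y'$, the image is annihilated by the connecting map
\[
H_c(X,Y) \to H_{c-1}(Y,Y') \cong H_{c-1}(X_e,X_e \cap Y') = T_{c-1}(E \setminus e).
\]
We may compute this map below a fixed $M$. The map to $I(M)$ used in Lemma~\ref{lem:colimit} sends $Y'$ to the sets other than $\{e\}$, and $X_e$ to the sets containing $e$. So the connecting map sends a top-dimensional cycle of $I(M)$ to its link at the vertex $e$. Up to a fixed sign, this is $\iota_e$.
\end{proof}

\subsection{From matroids to symbols} \label{sec:symbol}

We call $N \in X$ a {\bf partition matroid} if it is loopless and all its components have rank one. Choose a spanning tree on each component, and list the edges of these trees as $(e_1,f_1),\ldots,(e_c,f_c)$. The complex $I(N)$ is a join of boundaries of simplices, so $L(N)$ is infinite cyclic, generated by $z=(e_1-f_1) \wedge \cdots \wedge (e_c-f_c)$. Define
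\[
\theta_N : L(N) \to \KM_c(F), \qquad \theta_N(z) := \{ g_N(e_1,f_1), \ldots, g_N(e_c,f_c) \}.
\]

This does not depend on the list. Indeed, any two lists are related by transpositions, reversals of an edge, and replacements of $(e,f),(f,h)$ by $(e,f),(e,h)$. The first two moves negate both $z$ and the symbol. The third preserves $z$ and replaces $\{x,y\}$ by $\{x,-xy\}=\{x,y\}$. Note that $\theta_N=0$ if some gain of $N$ equals $1$.

\begin{lemma} \label{lem:ranktwo}
A connected $F$-matroid $M$ of rank two can be rescaled so that $\theta_N=0$ for every face $N$ of $M$ which is a partition matroid.
\end{lemma}

\begin{proof}
By (\ref{eq:face}), these faces are the sums $(M|A) \oplus (M/A)$, where $A$ is a parallel class. If $M$ has two parallel elements, rescale so that their gain is $1$. This gain occurs in all the faces.

Otherwise, number the elements $1,\ldots,t$, and put $p_{ij}=\varphi(i,j)$. In the face $N_i$ belonging to $A=\{i\}$, the gains are $g_i(j,l) = -p_{ij}/p_{il}$. They satisfy
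\begin{equation} \label{eq:triangle}
g_i(j,l)\, g_j(l,i)\, g_l(i,j) = 1 .
\end{equation}
Given a tree on $\{1,\ldots,t\}$, we can rescale so that one chosen gain along each of its edges is $1$. If $t=3$, we arrange that $g_3(1,2)=g_1(2,3)=1$, and then $g_2(3,1)=1$ by (\ref{eq:triangle}).

If $t \geq 4$, we arrange that
\[
g_4(3,2) = g_3(4,2) = 1 \qquad \text{and} \qquad g_i(j,3)=1,
\]
where $i$ runs through the list $2,5,\ldots,t$ while $j$ runs through the list $5,\ldots,t,1$. (For $t=4$ this means $i=2$ and $j=1$.) Then $\theta_{N_i}=0$ for all $i \neq 1$. Moreover
\[
x := g_1(3,2) = \frac{g_1(3,2)}{g_4(3,2)} = \frac{p_{13}p_{24}}{p_{12}p_{34}}, \qquad
y := g_1(4,2) = \frac{g_1(4,2)}{g_3(4,2)} = -\frac{p_{14}p_{23}}{p_{12}p_{34}} .
\]
The three-term Grassmann--Pl\"ucker relation says that $1 \in x \boxplus y$. So $\{x,y\}=0$, and $\theta_{N_1}=0$ as well.
\end{proof}

The next lemma deals with partition matroids which lie below $M$ without being faces of $M$.

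\begin{lemma} \label{lem:straighten}
Let $N \leq M$ be a partition matroid, and let $e,f$ be distinct parallel elements of $N$. Every $z \in L(N)$ is a sum of elements $z_i \in L(N_i)$, where each $N_i$ is a partition matroid which is a face of $M$ and in which $e,f$ are parallel with gain $g_N(e,f)$.
\end{lemma}

\begin{proof}
Loopless faces have dimension at least $c$, with equality exactly for partition matroids. By Lemma~\ref{lem:colimit}(2), for any $M' \in X$ the group $L(M')$ is therefore generated by the groups $L(N')$, where $N'$ runs through the partition matroids among the faces of $M'$.

Write $z = z' + e \wedge z''$, where $z'$ and $z''$ do not involve $e$. From $\partial z=0$ we get $\partial z' = -z''$ and $z = \partial(e \wedge z')$. Each monomial of $z'$ is the complement of a basis $B$ of $N$ containing $e$. Group these monomials according to the hyperplane $H$ of $M$ spanned by $B \setminus e$. This gives
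\[
z' = \sum_H \omega_H \wedge z_H ,
\]
where $\omega_H$ is the product of the elements outside $H \cup e$, and $z_H$ is a combination of cobases of $M|H$.

We claim that $\partial z_H=0$. To see this, classify the monomials in the equation $\partial z'=-z''$ by their complements in $E \setminus e$. For a monomial of $z''$ or of $\partial\omega_H \wedge z_H$, the complement is a basis of $M$. For a monomial of $\omega_H \wedge \partial z_H$, the complement spans $H$. The terms $\omega_H \wedge \partial z_H$ must therefore vanish separately.

It follows that $z = \sum_H \partial(e \wedge \omega_H) \wedge z_H$. The term indexed by $H$ lies in $L(M')$ for the face $M' = (M|H) \oplus (M/H)$, and every loopless face of $M'$ has $M/H$ as a component. Finally, if $H$ arises from the basis $B$ of $N$, then $(B \setminus e) \cup f$ is also a basis of $N$. So $f \notin H$, and these two bases compute the gain of $e,f$ both in $N$ and in $M/H$.
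\end{proof}

\begin{theorem} \label{thm:symbol}
There is a unique homomorphism $\theta : T_c(E) \to \KM_c(F)$ which restricts to $\theta_N$ for every partition matroid $N$.
\end{theorem}

\begin{proof}
Call a finite family $z_i \in L(N_i)$ a {\bf relation in $M$} if the $N_i \leq M$ are partition matroids and $\sum z_i=0$. Its {\bf defect} is $\sum \theta_{N_i}(z_i)$. Since $L(M)$ is generated by such groups $L(N_i)$, it suffices to prove that all defects vanish. We use induction on $c$, the case $c=0$ being trivial.

We first show that the defect does not change when an element $e$ is rescaled by $\lambda$ in $M$ and in all the $N_i$. If $e$ is a coloop of $N_i$, then $\theta_{N_i}$ is unchanged and $\iota_e z_i=0$. Otherwise we compute with a tree having $e$ as a leaf, and find that $\theta_{N_i}(z_i)$ increases by
\[
\{\lambda\} \cdot \theta_{N_i \backslash e}(\iota_e z_i).
\]
The elements $\iota_e z_i$ of the second kind, if there are any, form a relation in $M \backslash e$. By induction the total change is zero. So a relation has defect zero as soon as {\em some} rescaling makes all of its maps $\theta_{N_i}$ vanish.

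By Lemma~\ref{lem:colimit}(2), the relations among faces of $M$ are generated by the cellular boundaries of the loopless faces of dimension $c+1$. Such a face has one component of rank two, and its other components have rank one. By Lemma~\ref{lem:ranktwo}, these relations have defect zero.

Now let $N \leq M$ be any partition matroid. As $c \geq 1$, it has a parallel pair $e,f$. The relation given by Lemma~\ref{lem:straighten} has defect zero, because we can rescale so that $g_N(e,f)=1$. Every relation in $M$ is a sum of relations of this kind and a relation among faces.
\end{proof}

\subsection{From symbols to matroids} \label{sec:inverse}

Everything so far is compatible with adding coloops. We now pass to the limit, so that $E$ is countably infinite and all but finitely many elements of each matroid are coloops. We continue to write $T_c(E)$, $\theta$, and $\iota_e$.

Let $U$ be the direct sum of $F^\times$ and the group of finite sums $\sum n_e e$ with $n_e \in \ZZ$ and $\sum n_e=0$. We write $U$ additively, regard $F^\times$ as a subgroup, and put $\varepsilon := (-1,0)$. An {\bf edge} is an element $(x,e-f) \in U$ with $e \neq f$. A list of edges $u_i = (x_i,e_i-f_i)$ is a {\bf forest} if the vectors $e_i-f_i$ are linearly independent.

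A forest with $c$ edges determines a partition matroid $N$ with $g_N(e_i,f_i)=x_i$. Let
\[
\langle u_1,\ldots,u_c \rangle \in T_c(E)
\]
be the image of $(e_1-f_1) \wedge \cdots \wedge (e_c-f_c) \in L(N)$. These elements generate $T_c(E)$. They change sign when two edges are transposed or one edge is negated.

\begin{lemma} \label{lem:moves}
Let $u=(x,e-f)$ and $v=(y,f-h)$ be edges, and let $\mathbf{w}$ be a list of edges such that $(u,v,\mathbf{w})$ is a forest. Then, in the appropriate degrees,
\begin{enumerate}
\item $\langle u,v,\mathbf{w} \rangle = \langle u,u+v+\varepsilon,\mathbf{w} \rangle$, and
\item $\langle u,\mathbf{w} \rangle + \langle v,\mathbf{w} \rangle = \langle u+v,\mathbf{w} \rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two sides of (1) give the same matroid $N$ and the same element of $L(N)$.

For (2), take the rank two $F$-matroid on $\{e,f,h\}$ with $g_h(e,f)=x$ and $g_e(f,h)=y$, in the notation of Lemma~\ref{lem:ranktwo}. Then $g_f(e,h)=xy$ by (\ref{eq:triangle}). Add parallel elements and rank one summands as prescribed by $\mathbf{w}$, and call the result $M$. The three partition matroids in (2) are faces of $M$, and the identity already holds in $L(M)$.
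\end{proof}

\begin{lemma} \label{lem:multilinear}
There is an antisymmetric multilinear map $s : U^c \to T_c(E)$ which agrees with $\langle u_1,\ldots,u_c \rangle$ on forests.
\end{lemma}

\begin{proof}
Fix a forest $\mathbf{w}$ with $c-1$ edges. We first show that the function $u \mapsto \langle u,\mathbf{w}\rangle$, defined on the edges which join different components of $\mathbf{w}$, extends to a homomorphism on $U$. Write
\[
\langle (x,e-f),\mathbf{w} \rangle = b(e,f) + \kappa_{ef}(x), \qquad \text{where } \kappa_{ef}(1)=0 .
\]
For $e,f,h$ in three different components, Lemma~\ref{lem:moves}(2) gives
\[
b(e,f)+b(f,h)=b(e,h), \qquad \kappa_{ef}(x)+\kappa_{fh}(y)=\kappa_{eh}(xy).
\]
The second equation shows that $\kappa_{ef}=\kappa_{eh}=\kappa_{fh}$. There are infinitely many components, so all the $\kappa_{ef}$ are equal to a single homomorphism. Now choose an element $h$ which $\mathbf{w}$ does not meet, and put $b(h,h)=0$. The first equation, together with $b(f,e)=-b(e,f)$, gives $b(e,f)=b(e,h)-b(f,h)$. This provides the extension.

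Given $u_1,\ldots,u_c \in U$, write each $u_i$ as a sum of edges. Call these expressions {\em generic} if every choice of one edge from each of them is a forest. In that case let $s(u_1,\ldots,u_c)$ be the sum of the brackets of all these forests. By the previous paragraph, this sum is unchanged if we alter one of the expressions while keeping the system generic.

We can write $u_i$ as a sum of edges which all contain a prescribed new element $h_i$. If the $h_i$ are distinct and are used nowhere else, these expressions are generic. Given two generic systems, choose the $h_i$ to be new for both. Each system can then be changed into the one centered at the $h_i$, one expression at a time, through generic systems. Hence $s$ is well defined. Multilinearity and antisymmetry follow from the definition.
\end{proof}

\begin{lemma} \label{lem:steinberg}
Let $\mathbf{w} \in U^{c-2}$. Then $s(u,u+\varepsilon,\mathbf{w})=0$ for all $u \in U$, and $s(x,y,\mathbf{w})=0$ for all $x,y \in F^\times$ with $1 \in x \boxplus y$.
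\end{lemma}

\begin{proof}
By antisymmetry, $s(u,u+\varepsilon,\mathbf{w})$ is additive in $u$. We may thus assume that $u$ is an edge, and then, after expanding $\mathbf{w}$, that $(u,\mathbf{w})$ is a forest. The first assertion now follows from Lemma~\ref{lem:moves}(1), with $h$ a new element.

For the second, we may assume that $\mathbf{w}$ is a forest. Choose elements $e_1,\ldots,e_4$ which it does not meet. Define an alternating function $p_{ij}=\varphi(e_i,e_j)$ by $p_{13}=x$, $p_{14}=-y$, and $p_{ij}=1$ for the other pairs $i<j$. Since $1 \in x \boxplus y$, this is a Grassmann--Pl\"ucker function. Put
\[
\alpha=(-1,e_3-e_2), \qquad \beta=(1,e_4-e_2), \qquad \gamma=(1,e_1-e_3).
\]
The four faces $N_1,\ldots,N_4$ are given by the forests
\[
(\alpha+x,\ \beta+y), \quad (\gamma,\ \alpha-\beta), \quad (\alpha+\gamma+x,\ \beta), \quad (\alpha+\gamma+y+\varepsilon,\ \alpha).
\]
With the signs $+,-,-,+$, the corresponding elements of the exterior algebra add up to zero. Take the direct sum with the partition matroid of $\mathbf{w}$, and abbreviate $s(u,v,\mathbf{w})$ to $u \cdot v$. We obtain
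\begin{align*}
0 &= (\alpha+x)\cdot(\beta+y) - \gamma\cdot(\alpha-\beta) - (\alpha+\gamma+x)\cdot\beta + (\alpha+\gamma+y+\varepsilon)\cdot\alpha \\
&= x \cdot y + (\alpha \cdot y + y \cdot \alpha) + (\alpha+\varepsilon)\cdot\alpha \\
&= x \cdot y . \qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:milnor} and its corollaries} \label{sec:milnorproof}

\begin{proof}[Proof of Theorem~\ref{thm:milnor}]
By duality, $H := H_c(G_F(c),G_F(c-1))$ is the limit of the groups $H_c(X,X_o)$ as coloops are added. By Lemma~\ref{lem:inject}, we may regard $H$ as a subgroup of $T_c(E)$ which is annihilated by $\iota_e$ for all $e \neq o$. By Lemma~\ref{lem:steinberg}, $s$ induces a homomorphism $s : \KM_c(F) \to T_c(E)$. Since $\theta$ sends a forest to the symbol of its gains, $\theta \circ s$ is the identity. We will show that $H = s(\KM_c(F))$.

Let $x_1,\ldots,x_c \in F^\times$, and choose disjoint pairs $\{e_i,f_i\}$. In $G_F(1,\{e_i,f_i\})$, the faces of the matroids with gains $x_i$ and $1$ form two segments with the same endpoints. Their difference is a $1$-cycle. Under direct sum, the product of these $c$ cycles maps to an absolute $c$-cycle, which is a signed sum of $2^c$ cubes. Its class in $T_c(E)$ is $\pm s(x_1,\ldots,x_c)$, as we see from the generic expressions
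\begin{equation} \label{eq:constant}
x_i = (x_i,e_i-f_i) + (1,f_i-e_i).
\end{equation}
So $s(\KM_c(F))$ is contained in $H$ and consists of images of absolute classes.

Conversely, let $\xi \in H$. The group $U$ is generated by $F^\times$ and the edges $\tau_e := (1,e-o)$ with $e \neq o$. By Lemma~\ref{lem:steinberg}, two equal arguments $\tau_e,\tau_e$ of $s$ may be replaced by $\tau_e,\varepsilon$. We can therefore write $\xi$ as a finite sum
\[
\xi = \sum_{I} s(\tau_I,\kappa_I), \qquad \kappa_I \in \KM_{c-|I|}(F),
\]
where $I$ runs through subsets of $E \setminus o$, and $\tau_I$ lists the $\tau_e$ for $e \in I$ in a fixed order. Using (\ref{eq:constant}) with new elements, we see that $\iota_e\, s(\tau_I,\kappa)$ equals $\pm s(\tau_{I \setminus e},\kappa)$ if $e \in I$, and is zero otherwise.

Suppose that $\kappa_I \neq 0$ for some non-empty $I$, and choose such an $I$ to be maximal. Applying $\iota_e$ for all $e \in I$, and then $\theta$, sends $\xi$ to $\pm\kappa_I$. This is a contradiction, since the first of these operators annihilates $\xi$. Hence $\xi = s(\kappa_\emptyset)$.

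We have proved the isomorphism and the surjectivity, and naturality is clear from the definition of $\theta$. Surjectivity in rank $r+1$ implies that $H_r(G_F(r)) \to H_r(G_F(r+1))$ is injective. Together with Theorem~\ref{thm:stability}, this gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matsumoto}]
The Grassmann--Pl\"ucker functions themselves form a poset $\widetilde{G}_F$, which is a principal $F^\times$-covering of $G_F$. Over $G_F(1)$, this covering is an infinite join of copies of $F^\times$, which is contractible. Hence $G_F(1) \simeq BF^\times$, and the classifying map of the covering retracts $G_F$ onto $G_F(1)$ up to homotopy. The inclusion $G_F(1) \to G_F$ is $1$-connected, so $K_1(F) \cong F^\times$ and $\widetilde{G}_F$ is the universal cover.

On a finite subposet of $\widetilde{G}_F$, multiplication by $x \in F^\times$ is homotopic to the inclusion. To see this, take the direct sum with a path from $(1,0)$ to $(x,0)$ in the poset of rank one functions on two new elements. So $F^\times$ acts trivially on $H_2(\widetilde{G}_F)=K_2(F)$. The exact sequence
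\[
H_3(G_F) \to H_3(BF^\times) \to K_2(F) \to H_2(G_F) \to H_2(BF^\times) \to 0
\]
and the retraction now give $K_2(F) \cong H_2(G_F)/H_2(G_F(1))$. By Theorem~\ref{thm:milnor}, this is $H_2(G_F(2),G_F(1)) \cong \KM_2(F)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
By Theorems~\ref{thm:stability} and \ref{thm:milnor} and the universal coefficient theorem,
\[
H^r(G_F;A) \cong H^r(G_F(r);A), \qquad H^r(G_F(r),G_F(r-1);A) \cong \mathrm{Hom}(\KM_r(F),A).
\]
The second group maps onto the classes in the first which vanish on $G_F(r-1)$. It does so injectively, because $H_r(G_F(r))$ surjects onto $\KM_r(F)$. We take $c_r$ to be the image of the identity of $\KM_r(F)$.
\end{proof}

\subsection{Weak maps over a field} \label{sec:weakmaps}

From now on $k$ is a field. For binary matroids, the following lemma goes back to Lucas \cite{Lucas}.

\begin{lemma} \label{lem:weakface}
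If $N \leq M$ are $k$-matroids, then $N$ is a face of $M$.
\end{lemma}

\begin{proof}
Let $B$ be a basis of $N$. Represent $M$ and $N$ by matrices $(\mathrm{Id} \mid A)$ and $(\mathrm{Id} \mid A')$ with rows indexed by $B$. Each minor of $A'$ is either zero or equal to the corresponding minor of $A$.

Form a directed graph on $E$ with an arc $i \to j$ whenever $A_{ij} \neq 0$, and also an arc $j \to i$ whenever $A'_{ij} \neq 0$. Call the arc $i \to j$ {\em lost} if $A_{ij} \neq 0 = A'_{ij}$. We claim that no directed cycle contains a lost arc.

Otherwise, take a shortest such cycle; it has length at least four. It has no chord. Indeed, a lost chord would itself lie on a shorter cycle. A chord present in both directions would divide the cycle into two shorter ones, one of which contains a lost arc. Consequently, the minor of $A$ on the rows and columns of the cycle has exactly two non-zero terms. One term, $a$, comes from the arcs entering $B$, and survives in $A'$. The other, $b$, involves a lost arc. The corresponding minor of $A'$ is therefore $a$, which is neither $0$ nor $a+b$. This contradiction proves the claim.

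Choose $w : E \to \RR$ constant on strongly connected components and strictly increasing along all other arcs. Whenever $A_{ij} \neq 0$ we have $w(i) \leq w(j)$, with equality exactly when $A'_{ij} \neq 0$. So $B$ has minimum weight, and $M_w$ is represented by $(\mathrm{Id} \mid A')$.
\end{proof}

\subsection{From matroids to flags} \label{sec:flags}

Let $V=k^r$, and take the positive integers as ground set. A {\bf flagged configuration} $(\cF,S,v)$ consists of a flag $\cF : 0=V_0 \subsetneq \cdots \subsetneq V_t=V$, a finite set $S$ of positive integers, and for each $e \in S$ a non-zero vector $v_e$ in one of the quotients $V_i/V_{i-1}$. We require these vectors to span every quotient. They divide $S$ into an ordered list of {\bf blocks}, one for each quotient.

If $\cF'$ refines $\cF$, then $v_e$ has a {\bf leading term}, a non-zero vector in one of the quotients of $\cF'$. We write $(\cF',S',v') \leq (\cF,S,v)$ if $\cF'$ refines $\cF$, $S' \subseteq S$, and $v'_e$ is the leading term of $v_e$ for every $e \in S'$. This defines a poset $R$ with an action of $\GL(V)$, in which the stabilizer of $(\cF,S,v)$ is $U_{\cF}$.

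An element below $(\cF,S,v)$ is determined by its ordered list of blocks, since its flag is recovered by taking spans of the $v_e$. Distinct elements below $(\cF,S,v)$ therefore lie in distinct orbits, and $Q := R/\GL(V)$ is a poset. Its elements are the lists $(M_1,\ldots,M_t)$ of loopless $k$-matroids on disjoint non-empty finite sets, with total rank $r$. Let $D \subseteq Q$ consist of the one-term lists. Define
\[
\sigma : Q \to G_k(r), \qquad \sigma(M_1,\ldots,M_t) := M_1 \oplus \cdots \oplus M_t ,
\]
where all unused elements are loops.

Formula (\ref{eq:face}) gives the following description of the elements below $q \in Q$. Put $M=\sigma(q)$. Choose a spanning set $S'$ of non-loops of $M$, and a function $w : S' \to \RR$ which takes strictly larger values on later blocks of $q$ and for which $(M|S')_w$ is loopless. The level sets of $w$ are then the blocks of an element $q' \leq q$ with $\sigma(q')=(M|S')_w$, and every $q' \leq q$ arises in this way. In particular, $\sigma$ is order-preserving.

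\begin{lemma} \label{lem:sigma}
The map $\sigma : Q \to G_k(r)$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Fix $N \in G_k(r)$, and let $S'$ be its set of non-loops. The poset $\sigma^{-1}(N)$ has a greatest element, the one-term list. Suppose we know that
\[
Z := \{ q' \leq q \mid \sigma(q')=N \}
\]
is contractible whenever $M := \sigma(q) \geq N$. Then Theorem A shows that $\sigma^{-1}(G_k(r)_{\geq N})$ is homotopy equivalent to $\sigma^{-1}(N)$, and a second application of Theorem A proves the lemma.

Let $C$ be the set of functions $w : S' \to \RR$ which take strictly larger values on later blocks of $q$ and satisfy $(M|S')_w=N|S'$. It is defined by linear equations and strict linear inequalities, so it is convex. It is also non-empty. Indeed, Lemma~\ref{lem:weakface} provides a function satisfying the second condition, and adding a constant on each block of $q$ does not affect that condition.

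Membership in $C$ depends only on the ordered partition of $S'$ into level sets. Thus $C$ is a union of relatively open cones of the braid arrangement, and $Z$ is the opposite of the poset of these cones. A union of relatively open cones of a fan is homotopy equivalent to the poset of those cones. Hence $Z$ is contractible.
\end{proof}

\begin{lemma} \label{lem:phi}
There is a homotopy equivalence $\Phi : Q \to \RBS(V)$ which restricts to a homotopy equivalence $D \to B\GL(V)$.
\end{lemma}

\begin{proof}
Choose a representative $x_q \in R$ of each $q \in Q$, and let $\Phi(q)$ be its flag. If $q' \leq q$, the elements $g \in \GL(V)$ with $gx_{q'} \leq x_q$ form a single coset of $U_{\Phi(q')}$. This coset is a morphism $\Phi(q') \to \Phi(q)$, and in this way $\Phi$ becomes a functor.

Fix a flag $\cF$. The assignment $(q,gU_{\Phi(q)}) \mapsto gx_q$ identifies the comma category $\Phi/\cF$ with the poset $R_{\cF}$ of flagged configurations whose flag refines $\cF$. To prove that $R_{\cF}$ is contractible, we contract an arbitrary finite subposet $Z$ inside it.

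For each flag occurring in $Z$, choose bases of the quotients of $\cF$ adapted to that flag. Label all these vectors by a set $T$ which is disjoint from the labels used in $Z$. This gives a flagged configuration $(\cF,T,u)$. For each flag $\cF'$ occurring in $Z$, the leading terms $u'$ of $u$ span the quotients of $\cF'$. The inequalities
\[
(\cF',S',v') \ \leq\ (\cF',S' \cup T,v' \cup u') \ \geq\ (\cF',T,u') \ \leq\ (\cF,T,u)
\]
compare four order-preserving maps $Z \to R_{\cF}$, of which the first is the inclusion and the last is constant. So $R_{\cF}$ is contractible, and Theorem A applies. The same argument with only trivial flags proves the assertion about $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fields}]
Part (1) follows from Lemmas~\ref{lem:sigma} and \ref{lem:phi}. They also identify $\sigma : D \to G_k(r)$ with the canonical map $B\GL_r(k) \to \RBS(k^r)$. We use the following results of Clausen and {\O}rsnes Jansen \cite[\S 1.1]{COJ}; they attribute the second to Grodal.
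\begin{itemize}
\item If $k$ is infinite, this map is an isomorphism on homology with all local coefficients. On fundamental groups it is the quotient by the subgroup generated by the groups $U_{\cF}$, which is $\SL_r(k)$.
\item If $k$ is finite of characteristic $p$, this map is an isomorphism on homology with coefficients in $\ZZ[1/p]$. Moreover, $\RBS(k^r)$ is a simple space with the mod $p$ homology of a point.
\end{itemize}
The first of these gives (2).

The maps $D \to G_k(r)$ commute with adding a coloop. The universal cover of $D$ is the poset of spanning configurations in $k^r$, so on fundamental groups this operation is the standard inclusion $\GL_r(k) \to \GL_{r+1}(k)$. In the limit we obtain a map $B\GL(k) \to G_k$. If $k$ is infinite, this map is acyclic and its kernel on $\pi_1$ is $\SL(k)$, which proves (3).

Suppose that $k$ is finite. By \cite{Quillen72}, $B\GL(k)$ has the mod $p$ homology of a point. Our map is thus an isomorphism on homology with coefficients in both $\ZZ[1/p]$ and $\ZZ/p$, and hence on integral homology. Since $\pi_1(G_k)$ is abelian, the map factors through $B\GL(k)^+$. The resulting map $B\GL(k)^+ \to G_k$ is a homology isomorphism between simple spaces, so it is a homotopy equivalence.
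\end{proof}

\end{document}
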